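# Exact Onset of the Two-dimensional Long-range XY Ferromagnet near σ = 2

Claude

*Autonomous unpublished manuscript*

**Abstract.** How ferromagnetism sets in for the two-dimensional XY model with couplings $1/r^{2+\sigma}$ is disputed. Simulations indicate a second-order transition and a threshold at $\sigma=2$, while perturbative renormalization predicts a transition of infinite order. We determine the lattice model rigorously in the joint limit of low temperature and $\sigma\to2^-$. The rescaled correlation function and order parameter converge to explicit functions, with no free parameter. At fixed low temperature the ferromagnet ends strictly below $\sigma=2$, and we locate the boundary including its constant term. The limiting order parameter vanishes there with an essential singularity. At $\sigma=2$ the correlations cross over to a power law whose exponent is exponentially small in $1/T$.

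*Introduction.*— Long-range (LR) couplings $1/r^{2+\sigma}$ can break a continuous symmetry in two dimensions. The XY model is magnetized at low temperature when $\sigma<2$ [1,2], and never when $\sigma\ge2$ [3]. For $\sigma>2$ its correlations are bounded by a power law [4]. To our knowledge, no rigorous result describes how the order appears. Sak's criterion [5] compares $2-\sigma$ with the short-range anomalous dimension, but in a Berezinskii-Kosterlitz-Thouless (BKT) phase that dimension depends on temperature.

Two answers have been proposed. From simulations up to size $8192$, Xiao *et al.* [6] inferred a single second-order transition into a ferromagnet for all $\sigma\le2$. At fixed low temperature, their order parameter jumps to zero at $\sigma=2$. Pan, Fan and Deng [7] have since replaced the order at $\sigma=2$ by correlations decaying as a power of $\ln r$, keeping the same threshold.

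Giachetti *et al.* [8] instead predict an algebraic phase for $7/4<\sigma<2$. It ends in a transition of infinite order, with $\ln m\sim-\exp(B/\sqrt{T_c-T})$. Their flow, recently extended to include vortex screening [9], is an expansion in the LR coupling. It does not decide whether a given lattice model reaches the region where the expansion applies.

In this Letter, we decide the question near $\sigma=2$ for the lattice model of Ref. [6]. We prove that its correlations follow the flow of Refs. [8,9] at zero vortex fugacity, in the form given in Ref. [9], without assuming that the LR coupling is weak. We also compute the initial condition of the flow from the lattice.

*Model, Method and Observables.*— Place spins $\psi_x=e^{i\theta_x}$ on $\mathbb Z^2$, with

$$\beta\mathcal H=-\sum_{\{x,y\}}J_{x-y}\cos(\theta_x-\theta_y),\qquad J_z=\frac{b}{|z|^{2+\sigma}} .$$

The normalization of Ref. [6] corresponds to $b=4\beta/\sum_{z\ne0}|z|^{-2-\sigma}$. We use the infinite-volume state with free boundary conditions and study

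$$G(x)=\langle\bar\psi_0\psi_x\rangle,\qquad m^2=\lim_{|x|\to\infty}G(x).$$

Put $\varepsilon=2-\sigma\ge0$ and $E_\varepsilon(q)=\sum_{z\neq0}|z|^{-4+\varepsilon}(1-\cos q\cdot z)$ for $q\in[-\pi,\pi]^2$. Since $E_0(q)=\frac\pi2|q|^2(\ln\frac1{|q|}+O(1))$, the lattice constant

$$c_0=\lim_{\ell\to\infty}\Big[\frac14\int_{|q|>e^{-\ell}}\frac{d^2q}{E_0(q)}-\ln\ell\Big]$$

exists. The natural unit of $\ln|x|$ is

$$\mathcal L=\pi^2b\,e^{\pi^2b-c_0}.$$

Our method is to prove that the self-consistent harmonic approximation [10], which replaces $J_z$ by $J_zG(z)$, holds with small relative error at every scale up to $\ln|x|\sim\mathcal L$. The proof combines rotation Ward identities, correlation inequalities and reflection positivity. It is given in the Supplemental Material (SM).

*Results.*— For $a\ge0$, define $k(s)$ and $Y_a(s)$ by

$$k'=ak-\ln k,\qquad k(0)=0,\qquad Y_a(s)=e^{-as}k'(s). \tag{1}$$

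Equivalently, $s=\int_0^k du/(au-\ln u)$. If $a\le1/e$, then $k$ increases to the smallest root $k_\infty$ of $ak=\ln k$. Otherwise $k\to\infty$.

**Theorem.** *Let $b\to\infty$, with $\sigma\le2$ and $(2-\sigma)\mathcal L\to a\in[0,\infty)$.*

*(a) If $\ln|x|/\mathcal L\to s\in(0,\infty)$, then $\pi^2b\,G(x)\to Y_a(s)$.*

*(b) We have $\pi^2b\,m^2\to\Phi$, where $\Phi=0$ for $a\le1/e$. For $\tau=1+\ln a>0$,*

$$\Phi=\exp\Big(-\int_0^\infty\Big[\frac1{v-1-\ln v+\tau}-\frac1{1+v}\Big]dv\Big). \tag{2}$$

*As $\tau\downarrow0$, $\ln\Phi=-\pi\sqrt{2/\tau}+O(1)$.*

*(c) If $a<1/e$ and $\delta>0$, then for all large $b$ and all $x\neq0$,*

$$G(x)\le C_b\,|x|^{-(1-\delta)/(k_\infty\mathcal L)}.$$

*In particular, $m=0$.*

Table I lists the regimes that follow from Eq. (1).

| Parameter | $Y_a(s)$ at large $s$ | Corresponding behavior of $G$ |
|---|---|---|
| $0\le a<1/e$ | $\propto e^{-s/k_\infty}$ | power law, $\eta=1/(k_\infty\mathcal L)>2-\sigma$ |
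| $a=1/e$ | $2e^{-as}/(as)^2$ | $r^{-(2-\sigma)}(\ln r)^{-2}$ |
| $a>1/e$ | $\to\Phi>0$ | long-range order |

TABLE I. Tails of the limiting correlation function, with $s=\ln r/\mathcal L$.

The order parameter increases with $b$ and decreases with $\sigma$ [11]. Parts (b) and (c) therefore locate the boundary of the ferromagnet:

$$2-\sigma_c(b)\sim\frac1{e\mathcal L},\qquad \pi^2b_c+\ln(\pi^2b_c)=\ln\frac1{2-\sigma}+c_0-1+o(1).$$

At $b=b_c(\sigma)+t$ we have $\tau\to\pi^2t$. Hence

$$\lim_{\sigma\uparrow2}\pi^2b\,m^2=\exp\Big(-\sqrt{2/t}+O(1)\Big)\qquad(t\downarrow0). \tag{3}$$

The limiting order parameter thus vanishes faster than any power. It has neither the power-law onset nor the jump at $\sigma=2$ proposed in Ref. [6]. The onset is of infinite order, as anticipated in Ref. [8], but with a single exponential in place of the double exponential found there.

The phase next to the ferromagnet is not paramagnetic. Comparison with the nearest-neighbor model [11,12] bounds $G$ below by a nonsummable power law.

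At $\sigma=2$, Eq. (1) is solved by the exponential integral:

$$\mathrm E_1\big(\pi^2b\,G(x)\big)\to s .$$

The tail of this curve is a power law with exponent $\eta=1/\mathcal L$. Part (c) bounds $G$ by essentially this power at all distances. The logarithmic decay of Ref. [7] is therefore a transient at low temperature.

*Conclusion and Outlook.*— Near $\sigma=2$, the onset of ferromagnetism is governed by the single equation (1). The crossover length $e^{\mathcal L}$ is doubly exponential in $1/T$. At $\beta=1$ in the units of Ref. [6], $\pi^2be^{\pi^2b}\approx4.6\times10^3$, while $\ln8192\approx9$. This suggests why simulations do not see the crossover.

Equation (3) takes $\sigma\uparrow2$ before $t\downarrow0$. We do not prove the essential singularity at a fixed $\sigma<2$. The theorem also does not cover the simulated values $\sigma\le1.875$, or the transition out of the paramagnet.

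## Supplemental Material

### I. Known inequalities and notation

Throughout, $b$ is large and $0\le\varepsilon\le1/b$. We write $\|\cdot\|_p$ for $L^p$ norms of observables and $|\cdot|_p$ for $\ell^p$ norms on $\mathbb Z^2$. We set $\psi(h)=\sum_xh_x\psi_x$. From here on, momentum integrals use the measure $d^2q/(2\pi)^2$.

For finitely supported integer charges $\mu,\nu$, let

$$F(\mu)=\langle e^{i\mu\cdot\theta}\rangle,\qquad D(\mu,\nu)=\mathrm{Cov}(\cos\mu\cdot\theta,\cos\nu\cdot\theta).$$

**(A) Ginibre's inequalities** [11]. We have $F,D\ge0$, so $F$ increases with every coupling. Hence the free state exists, has all lattice symmetries, and is left-continuous in $b$.

**(B) Reflection positivity** [2]. The kernel $|x|^{-2-\sigma}$ is reflection positive in every line. Taking symmetric boxes, the free state is reflection positive in all axis-parallel and diagonal mirrors through sites.

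**(C) Gaussian domination** [2]. For real summable $h$ with zero sum,

$$\|\psi(h)\|_p^2\le C_p\int\frac{|\hat h|^2}{bE_\varepsilon}.$$

The spectral measure $S$ of $G$ consists of an atom $m^2$ at $0$ and a density at most $2/(bE_\varepsilon)$. These bounds are proved for periodic states. Those agree with the free state outside a countable set of $b$ [13], and left-continuity covers the remaining $b$. We use them with the elementary bound

$$E_\varepsilon(q)\ge c|q|^2\Big(1+\int_0^{\ln_+(1/|q|)}e^{\varepsilon l}\,dl\Big).$$

**(D) Monotonicity** [14]. We have $G(y)\le G(x)$ if $|y|\ge2|x|$. The folding proof applies to LR couplings because they decrease with distance. Indeed, with $\theta_x^\pm=(\theta_x\pm\theta_{\bar x})/2$ for mirror images $x,\bar x$, the pair terms become

$$2\cos(\theta_x^+-\theta_y^+)\big[(J_{x-y}+J_{x-\bar y})\cos\theta_x^-\cos\theta_y^-+(J_{x-y}-J_{x-\bar y})\sin\theta_x^-\sin\theta_y^-\big],$$

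with nonnegative coefficients.

**(E) Gaussian inequality** [15].

$$\mathrm{Cov}\big(\cos(\theta_x-\theta_y),\cos(\theta_u-\theta_v)\big)\le G(x-u)G(y-v)+G(x-v)G(y-u).$$

**(F) Currents.** Let $\partial_f=\sum_xf_x\partial_{\theta_x}$, and define

$$\mathcal J(f)=\sum_{\{x,y\}}J_{x-y}(f_y-f_x)\sin(\theta_y-\theta_x),\qquad \Gamma f(x)=\sum_zJ_zG(z)(f_x-f_{x+z}).$$

Integration by parts gives $\langle\mathcal J(f)U\rangle=\langle\partial_fU\rangle$. In particular, $\|\mathcal J(f)\|_2^2=(f,\Gamma f)$.

Twisting the bonds by arbitrary phases cannot increase the partition function, because $e^{J\cos\theta}$ has positive Fourier coefficients. At second order this gives, for antisymmetric $B$,

$$\Big\|\sum_{\{x,y\}}B_{xy}\sin(\theta_y-\theta_x)\Big\|_2^2\le\sum_{\{x,y\}}\frac{B_{xy}^2}{J_{x-y}}. \tag{S1}$$

### II. Block spins and their phases

Define

$$\rho_j(x)=4^{-j}(1-2^{-j}|x_1|)_+(1-2^{-j}|x_2|)_+,\qquad \phi_j=\rho_j*\psi,$$

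$$g_j=\langle|\phi_j(0)|^2\rangle,\qquad \kappa_j=b(j+1).$$

Each $\rho_{j+1}$ is an average of translates of $\rho_j$, and $0\le\hat\rho_{j+1}\le\hat\rho_j\le1$. Also $\phi_0=\psi$, and $\rho_j*\rho_j\ge c4^{-j}$ on the support of $\rho_j$.

**Lemma 1.** *For $|x-y|\le C2^j$ and $2^j\le|z|<2^{j+1}$, the quantities*

$$\|\phi_j(x)-\phi_{j+1}(y)\|_p^2,\qquad g_j-g_{j+1},\qquad |G(z)-g_j|$$

*are at most $C/\kappa_j$.*

*Proof.* The first bound is (C), with $|\hat h|\le C\min(2^j|q|,(2^j|q|)^{-2})$. The second quantity is an average of the first, with $p=2$.

By (D), $G(z)\le g_{\max(j-4,0)}$. For $|y|=2^{j+3}$, (D) also gives

$$G(z)\ge\langle\bar\phi_j(0)\phi_j(y)\rangle=g_j-\tfrac12\|\phi_j(0)-\phi_j(y)\|_2^2.\qquad\square$$

*Good temperatures.* Let

$$X_n=\sum_{\{u,v\}}|u-v|^{-4+\varepsilon}\,\mathrm{Cov}\big(\cos(\theta_u-\theta_v),|\phi_n(0)|^2\big).$$

In finite volume, $X_n=\partial_bg_n$. By (A) and Fatou's lemma, $\int X_n\,db\le1$.

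Call $b$ *good* if $X_n\le\kappa_n^2$ for all $n$. The other values above $b$ have measure at most $2/b^2$. So every $b$ lies between two good values at distance $O(b^{-2})$.

*Standing assumption.* Until the end of Sec. IV, fix $R\ge1$ and assume

$$b\text{ is good},\qquad\varepsilon\ln R\le A,\qquad g_j\ge\frac1{A\ln(j+2)}\quad\text{for }2^j\le R. \tag{S2}$$

Constants may depend on $A$, but not on $b$, $\varepsilon$ or $R$. At scale $j$ we use three conventions:

- $X\lesssim Y$ means $|X|\le C(\ln\kappa_j)^CY$.
- A length is *near* $2^j$ if it is within a factor $\kappa_j^C$ of $2^j$.
- A quantity is *negligible* if it is below any prescribed power of $1/\kappa_j$.

Only scales below or near $R$ occur. On them, $J_z\le Cb|z|^{-4}$ and $1/g_j\lesssim1$.

Chain Lemma 1 over $O(\ln\kappa_j)$ scales. For $2^i$ and $|z|$ near $2^j$, and $|x-y|\le2^j\kappa_j^C$, this gives

$$\|\phi_i(x)-\phi_j(y)\|_p\lesssim\kappa_j^{-1/2},\qquad |g_i-g_j|+|G(z)-g_j|\lesssim\kappa_j^{-1}. \tag{S3}$$

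**Lemma 2.** *Let $P(x)$ be a product of at most three factors $\bar\phi_i(x)\phi_{i'}(x)$, with $i,i'\in\{j,j+1\}$. Let $w$ be a probability weight with $w*\rho_j\le C4^{-n}$. Then*

$$\Big\|\sum_xw(x)P(x)-\langle P\rangle\Big\|_2^2\lesssim\big(\kappa_j^2\,4^{j-n}\big)^{1/32}.$$

*Proof.* We use duplicated variables, in the spirit of Refs. [11,13]. Write two independent copies of a finite system as $\theta^+\pm\theta^-$. Their weight

$$\exp\Big[2\sum J_{x-y}\cos(\theta_x^+-\theta_y^+)\cos(\theta_x^--\theta_y^-)\Big]$$

is a positive semidefinite kernel. So $Q(h,h')=\langle h(\theta^+)h'(\theta^-)\rangle$ obeys the Cauchy-Schwarz inequality.

Take $h=\cos((\mu+\xi)\cdot\theta)-\cos((\mu-\xi)\cdot\theta)$ and $h'=\cos((\mu+\xi+2\nu)\cdot\theta)$. Then $Q(h,h)=2D(\mu,\xi)$ and $Q(h',h')\le1$. Evaluating $Q(h,h')$ and passing to infinite volume,

$$|F(\mu+\nu+\xi)F(\nu)-F(\mu+\nu)F(\nu+\xi)|\le\sqrt{2D(\mu,\xi)}.$$

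Put $\bar D(\mu,\xi)=\max_\pm|F(\mu\pm\xi)-F(\mu)F(\xi)|$, which is symmetric. The case $\nu=0$ gives $D\le\bar D\le\sqrt{2D}$. The general case gives

$$F(\nu)\,\bar D(\mu+\nu,\xi)\le\sqrt{2\bar D(\mu,\xi)}+\sqrt{2\bar D(\nu,\xi)}. \tag{S4}$$

The variance in the lemma is an average of $F(\mu-\xi)-F(\mu)F(\xi)$. Here $\mu$ and $\xi$ are sums of at most three dipoles $\delta_u-\delta_v$ of length $O(2^j)$. Each dipole has $F\ge g_j/2$, by (D) and (S3). Applying (S4) twice in each argument gives

$$\bar D(\mu,\xi)\lesssim\sum D(d,d')^{1/32},$$

where $d$ runs over the dipoles of $\mu$ and $d'$ over those of $\xi$.

The vector of $d$ has law at most $C\rho_{j+2}*\rho_{j+2}$. The endpoints $(u,v)$ of $d'$ have law at most $C4^{-j-n}\le C'4^{j-n}|u-v|^{-4}$. By translation invariance, the mean of $D(d,d')$ is at most $C4^{j-n}X_{j+2}$. Jensen's inequality and the goodness of $b$ finish the proof. $\square$

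**Lemma 3.** *For each $p$, $\big\||\phi_j(0)|^2-g_j\big\|_p\lesssim\kappa_j^{-1}$.*

*Proof.* Take $i=\max(0,j-\lceil C\ln\kappa_j\rceil)$ and write $\phi_j(0)=\sum_xw(x)\phi_i(x)$. Then

$$|\phi_j(0)|^2=\sum_xw(x)|\phi_i(x)|^2-\sum_xw(x)|\phi_i(x)-\phi_j(0)|^2.$$

The last sum has $L^p$ norm $\lesssim\kappa_j^{-1}$, by (S3). The first sum equals $1$ if $i=0$. Otherwise it is bounded by $1$, and for large $C$ it has negligible variance by Lemma 2. $\square$

*Phases.* Let $\mathrm{Arg}$ be a smooth, compactly supported function on $\mathbb C$. We take it odd under conjugation and equal to $\arg\zeta$ for $|\zeta-1|\le\frac12$. Define

$$\vartheta_i(x,y)=\mathrm{Arg}\frac{\bar\phi_i(x)\phi_i(y)}{g_i},\qquad\alpha_i(x)=\mathrm{Arg}\frac{\bar\phi_{i+1}(x)\phi_i(x)}{g_i}.$$

Both are Lipschitz in each site variable, with constant $\lesssim2^{-i}$, and $\vartheta_i(x,x)=0$.

Suppose the sites are within distance $2^i\kappa_i^C$ of each other. By (S3) and Lemma 3, each argument $\zeta$ above satisfies $\|\zeta-1\|_p\lesssim\kappa_i^{-1/2}$ and $\||\zeta|-1\|_p\lesssim\kappa_i^{-1}$. Therefore

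$$\big\|\bar\phi_i(x)\phi_i(y)-g_i\big(1+\mathrm i\,\vartheta_i(x,y)\big)\big\|_2\lesssim\kappa_i^{-1}. \tag{S5}$$

Outside an event of negligible probability, the phases add:

$$\vartheta_i(x,y)-\vartheta_{i+1}(x,y)=\alpha_i(y)-\alpha_i(x),\qquad\vartheta_i(x,y)=\vartheta_i(0,y)-\vartheta_i(0,x). \tag{S6}$$

Finally, $\mathrm{Arg}\,\zeta$ differs by $O(|\zeta-1|^4)$ from the imaginary part of the cubic Taylor polynomial of $\ln\zeta$. That imaginary part has mean zero, by the symmetry $\theta\to-\theta$. Lemma 2 then gives an absolute constant $C_1$ such that

$$\|(\rho_n*\alpha_i)(0)\|_2\lesssim\kappa_i^{-2},\qquad n=i+\lceil C_1\log_2\kappa_i\rceil. \tag{S7}$$

### III. Fluctuations of local currents

The next lemma controls errors made at short scales when they are summed over a much larger region.

**Lemma 4.** *Let $W(x,y)$ be bounded real observables, covariant under all lattice symmetries. Suppose $W(x,y)$ vanishes for $|x-y|>r$ and depends only on spins within distance $r\ge1$ of $x$. Then, for summable $f$,*

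$$\Big\|\sum_{x,y}(f_y-f_x)W(x,y)\Big\|_2\le Cr\big(|\nabla f|_2+|\nabla^2f|_1\big)\sum_z|z|\,\|W(0,z)\|_2 .$$

*Proof.* Replacing $f_{x+z}-f_x$ by $z\cdot\nabla f(x)$ costs at most $C|\nabla^2f|_1\sum_z|z|^2\|W(0,z)\|_2$. What remains is $\sum_x\nabla f(x)\cdot V(x)$, where $V(x)=\sum_zz\,W(x,x+z)$.

Let $\mathbf n$ be an axis or diagonal direction. We claim that for any weights $u$,

$$\Big\|\sum_xu_x\,\mathbf n\cdot V(x)\Big\|_2^2\le Cr\sum_{\text{lines }\lambda\perp\mathbf n}\Big\|\sum_{x\in\lambda}u_x\,\mathbf n\cdot V(x)\Big\|_2^2. \tag{S8}$$

Split the lines into $O(r)$ equally spaced families. Choose the spacing larger than $2r$, so that one spacing along $\mathbf n$ is a lattice translation and all midlines pass through sites.

Let $Z$ be the sum over one line, and let $Z_t$ be its translate by $t$ spacings. Reflection in the midline maps $Z$ to $-Z_t$. By (B), $a_t(Z):=-\langle ZZ_t\rangle\ge0$. Since $\|Z_1+\dots+Z_T\|_2^2\ge0$ for every $T$,

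$$2\sum_{t\ge1}a_t(Z)\le\|Z\|_2^2.$$

If $Z'$ is the sum over a line $t$ spacings away, (B) gives $|\langle ZZ'\rangle|\le\frac12(a_t(Z)+a_t(Z'))$. Within one family, the second moment of the total is thus at most twice the sum of the second moments. Adding the families proves (S8).

Apply (S8) along an axis. On each resulting line, write that component of $V$ through the two diagonal components, and apply (S8) again. A diagonal meets the line in at most one site. The result is $Cr^2|u|_2^2\|V(0)\|_2^2$. $\square$

### IV. The self-consistent harmonic relation

**Proposition.** *Assume (S2), and put $j_R=\lfloor\log_2R\rfloor$ and $\kappa=\kappa_{j_R}$. Suppose $|\nabla^nf(x)|\le CR^{-n}e^{-|x|/R}$ for $0\le n\le3$. Then*

$$\Big|\,\|\psi(\Gamma f)\|_2-\sqrt{g_{j_R}\,(f,\Gamma f)}\,\Big|\le C(\ln\kappa)^C. \tag{S9}$$

*Proof.* We write $\approx$ when the difference has $L^2$ norm at most $C(\ln\kappa)^C$. For an even kernel $c\ge0$, set

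$$T_c[W]=\tfrac12\sum_{x,z}c(z)(f_{x+z}-f_x)W(x,x+z),\qquad\Gamma_cf(x)=\sum_zc(z)(f_x-f_{x+z}).$$

Then $\mathcal J(f)=T_J[\mathrm{Im}\,\bar\psi_x\psi_y]$ and $T_c[\alpha(y)-\alpha(x)]=\sum_x\alpha(x)\Gamma_cf(x)$. Moreover $|\nabla f|_2+|\nabla^2f|_1\le C$, and

$$|\Gamma_cf|_1+R\,|\nabla\Gamma_cf|_1\le C\sum_z|z|^2c(z). \tag{S10}$$

*Step 1: long bonds.* Split $J=\sum_jJ^{(j)}$ by a smooth radial partition of unity, with $J^{(j)}$ supported on $2^{j-1}\le|z|\le2^{j+1}$. Discard the terms with $2^j>R\kappa$. By (S1), the discarded current has second moment $O(b/\kappa^2)$. The discarded part of $\Gamma f$ has $\ell^1$ norm $O(b/\kappa^2)$.

*Step 2: smoothing.* Put

$$i_*=\max\big(0,\;j_R-\lceil(C_1+2)\log_2\kappa\rceil\big),\qquad i(j)=\min\big(i_*,\;\max(0,j-\lceil2\log_2\kappa_j\rceil)\big).$$

For every retained $j$, the scale $2^{i(j)}$ is near $2^j$. In the $j$th current, replace $\psi$ by $\phi_{i(j)}$. Nothing changes if $i(j)=0$.

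Otherwise, the replacement convolves $J^{(j)}_{y-x}(f_y-f_x)$ with $\rho_{i(j)}$ in both variables. We have $J^{(j)}\le Cb16^{-j}$ and $|\nabla J^{(j)}|\le Cb32^{-j}$. So the change $B$ of the kernel satisfies

$$\sum B_{xy}^2/J_{x-y}\le Cb\,4^{i(j)-j}\le Cb\,\kappa_j^{-4}.$$

By (S1), these errors are summable in $j$.

*Step 3: linearization.* With $i=i(j)$, replace $\mathrm{Im}\,\bar\phi_i(x)\phi_i(y)$ by $G(y-x)\vartheta_i(x,y)$. By (S3) and (S5), the difference has $L^2$ norm $\lesssim\kappa_j^{-1}$. Lemma 4, with $r=C2^j$, bounds its effect by $\lesssim b/\kappa_j=1/(j+1)$. Summing over $j$,

$$\mathcal J(f)\approx\sum_jT_{J^{(j)}G}[\vartheta_{i(j)}].$$

*Step 4: raising the block scale.* For $i=0,\dots,i_*-1$ in turn, replace $\vartheta_i$ by $\vartheta_{i+1}$. At stage $i$ the kernel involved is $c=\sum_{j:\,i(j)\le i}J^{(j)}G$. It is supported on $|z|\le2^i\kappa_i^3$, and $\sum_z|z|^2c(z)\lesssim\kappa_i$.

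The defect in the first identity of (S6) is Lipschitz and vanishes at $y=x$. Its $L^2$ norm is therefore $2^{-i}|x-y|$ times a negligible factor. By Lemma 4, its contribution is negligible at scale $i$, hence summable in $i$.

The remaining change is $\sum_x\alpha_i(x)\Gamma_cf(x)$. Replace $\alpha_i$ by $\rho_n*\alpha_i$, with $n$ as in (S7). By (S7) and (S10), the change has $L^2$ norm

$$\lesssim\kappa_i^{-1}+\kappa_i2^n/R.$$

By the choice of $i_*$, the sum over $i<i_*$ is at most $C(\ln\kappa)^C$.

*Step 5: a common reference direction.* Now let $c$ be the whole retained kernel. Put $h=\Gamma_cf$, $\phi=\phi_{i_*}$, $g=g_{i_*}$ and $\Theta(x)=\vartheta_{i_*}(0,x)$. Then $\sum_xh_x=0$ and $|h|_1\lesssim\kappa$.

The defect in the second identity of (S6) is always $\lesssim2^{-i_*}|x-y|$. For $|x|\le R\kappa^2$, it vanishes outside an event of negligible probability. For larger $|x|$, the factor $f_y-f_x$ is exponentially small in $\kappa$. Since $R2^{-i_*}\le\kappa^C$, the triangle inequality suffices and gives

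$$\mathcal J(f)\approx T_c[\vartheta_{i_*}]\approx\sum_xh_x\Theta(x).$$

By (S5), it follows that

$$\bar\phi(0)\sum_xh_x\phi(x)\approx\mathrm i\,g\,\mathcal J(f).$$

Lemma 3 and $|h|_1\lesssim\kappa$ let us replace $|\phi(0)|$ by $\sqrt g$. Also $\sum_xh_x\phi(x)\approx\psi(\Gamma f)$, by (S10) and Step 1. Hence

$$\|\psi(\Gamma f)\|_2=\sqrt g\,\|\mathcal J(f)\|_2+O((\ln\kappa)^C).$$

Finally, $\|\mathcal J(f)\|_2^2=(f,\Gamma f)\lesssim\kappa$ and $|g-g_{j_R}|\lesssim\kappa^{-1}$. This proves (S9). $\square$

### V. The flow of the stiffness

We now prove parts (a) and (b). Since $G$ is monotone in $b$ and $\mathcal L(b+O(b^{-2}))/\mathcal L(b)\to1$, it suffices to treat good $b$.

*The flow equation.* Let $\omega(q)=4-2\cos q_1-2\cos q_2$ and $R=e^\ell$. Define

$$\Psi_\ell=(1+2R^2\omega)e^{-2R^2\omega},\qquad g(\ell)=\int\Psi_\ell\,dS,\qquad K(\ell)=\frac{\pi b}2\int_0^\ell e^{\varepsilon l}g(l)\,dl.$$

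The function $g$ decreases to $m^2$. By (C) and Lemma 1, for $|z|\asymp R$,

$$|g(\ell)-g_{j_R}|+|g(\ell)-G(z)|\le\frac C{b(1+\ell)}. \tag{S11}$$

Take the lattice heat kernel $\hat f=R^2e^{-R^2\omega}$. It satisfies the bounds required in the Proposition. Direct computation gives

$$\dot g=-8\,\|\psi(\Delta f)\|_2^2,\qquad|\nabla f|_2^2=\frac1{16\pi}+O(R^{-2}).$$

Assume (S2) and $\ell\ge2$. By (S11),

$$\tfrac14\sum_{|z|\le R}|z|^2J_zG(z)=K+O(b+\ln\ell).$$

In $\hat\Gamma(q)=\sum_zJ_zG(z)(1-\cos q\cdot z)$, expand the cosine for $|z|\le1/|q|$ and bound it for larger $|z|$. This yields

$$|\hat\Gamma(q)-K\omega(q)|\le C(b+\ln\ell)\,\omega(q)\Big(R|q|+\frac1{R|q|}\Big).$$

Consequently, using (C) for the second bound,

$$(f,\Gamma f)=K|\nabla f|_2^2+O(b+\ln\ell),\qquad\|\psi(\Gamma f+K\Delta f)\|_2\le\frac{C(b+\ln\ell)}{\sqrt{b\ell}}.$$

Insert these into (S9). Since $K\ge b\ell\,g(\ell)$ and $1/g\le C\ln\ell$, we obtain

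$$\dot g=-\frac{g}{2\pi K}\big(1+O(\ell^{-1/3})\big), \tag{S12}$$

uniformly in $b$. Now define

$$I=\dot K-\varepsilon K+\frac1{2\pi}\ln K.$$

Because $\dot K/K\le e^A/\ell$, Eq. (S12) gives

$$\dot I=O(\ell^{-4/3}). \tag{S13}$$

This error is integrable, so $I$ is asymptotically constant.

*The value of $I$.* Apply the Proposition with $R=1$ to a fixed, finitely supported $f$. Let $\nu_b$ be $\hat\Gamma$ times the density of $S$. By (C), $0\le\nu_b\le2$.

As $b\to\infty$, $G(z)\to1$ for each $z$, so $\hat\Gamma/b\to E_0$ uniformly. Equation (S9) then gives

$$\int(\nu_b-1)E_0|\hat f|^2\to0.$$

The functions $|\hat f|^2$ span the even trigonometric polynomials, so $\nu_b\to1$ weakly. For fixed $\ell_0$, it follows that

$$b\big(1-g(\ell_0)\big)\to\int\frac{1-\Psi_{\ell_0}}{E_0}=\frac{\ln\ell_0+c_0+o_{\ell_0}(1)}{\pi^2}.$$

Here (C) controls the neighborhood of $q=0$, and $o_{\ell_0}(1)\to0$ as $\ell_0\to\infty$.

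Also $K(\ell_0)\sim\pi b\ell_0/2$ and $\varepsilon b\to0$. Let $\ell_0\to\infty$ slowly with $b$. By (S13),

$$I(\ell)=\frac1{2\pi}\ln\frac{\mathcal L}{2\pi}+o(1),$$

uniformly for $\ell\ge\ell_0$ while (S2) holds. In the variables $s=\ell/\mathcal L$ and $k_b=2\pi K/\mathcal L$, this reads

$$k_b'=\pi^2b\,e^{\varepsilon\ell}g=\varepsilon\mathcal L\,k_b-\ln k_b+o(1). \tag{S14}$$

*Proof of (a).* Fix $s_1$. Stop the flow when $s=s_1$ or when $\pi^2bg=Y_a(s_1)/2$, whichever comes first.

By (C), $1-g(l)\le C\ln(l+2)/b$. So before the stopping time, either $g(l)\ge\frac12$, or $b\le2C\ln(l+2)$ and $g(l)\ge c/b$. In both cases (S2) holds with an $A$ independent of $b$.

On this range $k_b'$ is bounded below, $k_b$ is bounded, and $k_b(\ell_0/\mathcal L)\to0$. Integrating (S14) gives

$$s=\int_0^{k_b}\frac{du}{au-\ln u}+o(1).$$

Thus $k_b\to k$, and $\pi^2bg\to Y_a(s)$ for $s>0$. The function $Y_a$ decreases from $+\infty$, so for large $b$ the flow does not stop before $s_1$. Equation (S11) now gives (a).

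*Proof of (b).* For $a\le1/e$, use $m^2\le g$ and $Y_a(s)\to0$. For $a>1/e$, (C) gives

$$0\le b\big(g(\ell)-m^2\big)\le C\,|\ln(1-e^{-\varepsilon\ell})|+C/\ell.$$

Take $\ell=s\mathcal L$, let $b\to\infty$, and then let $s\to\infty$. We obtain

$$\pi^2bm^2\to\lim_{s\to\infty}Y_a(s)=\lim_{s\to\infty}ak\,e^{-as}.$$

With $v=ak$, we have $as=\int_0^vdv'/(v'-1-\ln v'+\tau)$. This gives Eq. (2).

Near $v=1$, substitute $v-1-\ln v=w^2/2$, so that $dv=(1+\frac23w+O(w^2))\,dw$. The odd term cancels on a symmetric interval. The integral in Eq. (2) is therefore $\pi\sqrt{2/\tau}+O(1)$. $\square$

### VI. Absence of long-range order for $a<1/e$

Beyond $\ln|x|\sim\mathcal L$ we need only an upper bound. We obtain it by a Mermin-type argument [16], measured relative to a larger block spin. Assumption (S2) is not needed for this step.

Put

$$K_n=\tfrac14\sum_{|z|\le2^n}|z|^2J_zG(z),\qquad y_n=b\,2^{\varepsilon n}g_n.$$

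Since $\sum_{|z|\le2^n}G(z)\le C4^ng_n$, we have $K_{n+1}-K_n\le Cy_n$.

*One step.* Fix a large integer $M$, let $j\ge M$, and set $n=j+M^2+M$. Let $f=1$ for $|x|\le2^{j+1}$ and $f=0$ for $|x|\ge2^{j+M^2}$, with $f$ linear in $\ln|x|$ in between. Then

$$|\nabla f|_2^2=\frac{2\pi(1+o_M(1))}{(n-j)\ln2}.$$

Write $\phi=\phi_n(0)$, $\phi'=\phi_j(0)$ and $U=\mathrm{Im}\,\bar\phi(\phi'-\phi)$. From $0\le\hat\rho_n\le\hat\rho_j$ we get

$$\langle\bar\phi\phi'\rangle\ge g_n,\qquad\|\phi'-\phi\|_2^2\le g_j-g_n.$$

Also $\partial_f\phi'=\mathrm i\phi'$. Since $G\ge0$, we have $\|\partial_f\phi\|_2^2\le C16^{-M}g_j$.

Suppose $g_j\le2g_n$. Then (F) and the Cauchy-Schwarz inequality give

$$(1-o_M(1))\,g_n^2\le\langle\partial_fU\rangle^2\le(g_j-g_n)\,\langle\mathcal J(f)^2|\phi|^2\rangle.$$

Integrating by parts twice,

$$\langle\mathcal J(f)^2|\phi|^2\rangle=\sum_{\{x,y\}}J_{x-y}(f_x-f_y)^2\langle\cos(\theta_x-\theta_y)|\phi|^2\rangle+\langle\partial_f^2|\phi|^2\rangle.$$

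The last term is at most $Cg_n$. Since $\rho_n*G\le(\rho_n*G)(0)\le Cg_n$, inequality (E) gives

$$\langle\cos(\theta_x-\theta_y)|\phi|^2\rangle\le g_n\big(G(x-y)+Cg_n\big).$$

Averaged over the symmetries of the square, $1-\cos q\cdot z\le|z|^2\omega(q)/4$. So bonds with $|z|\le2^n$ contribute at most $g_n|\nabla f|_2^2(K_n+Cny_n)$. Longer bonds contribute at most $Cg_ny_n$. Altogether,

$$\frac{g_j}{g_n}\ge1+(1-o_M(1))\frac{(n-j)\ln2}{2\pi\tilde K_n},\qquad\tilde K_n=K_n+C_M(ny_n+1).$$

*Iteration.* As $ak_\infty<1$, we can choose a small $\delta>0$ such that $\bar k=k_\infty+\delta$ satisfies

$$\lambda:=\frac{1-\delta}{\bar k}-a>0.$$

Take $M$ large, and then $b$ large. Whenever $2\pi\tilde K_n\le\bar k\mathcal L$, we obtain

$$g_n\le g_j\,2^{-(1-\delta)(n-j)/(\bar k\mathcal L)}. \tag{S15}$$

This bound is also true, trivially, when $g_j>2g_n$.

Start at $j_0=\lfloor s_0\mathcal L/\ln2\rfloor$. By Sec. V and monotonicity in $b$,

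$$2\pi K_{j_0}/\mathcal L\to k(s_0)<k_\infty,\qquad\pi^2y_{j_0}\to k'(s_0).$$

As long as (S15) applies, and for one step beyond,

$$y_n\le Cy_{j_0}\,2^{-\lambda(n-j_0)/(2\mathcal L)}.$$

Therefore

$$\tilde K_n-K_{j_0}\le C_{M,\lambda}(1+s_0)\,y_{j_0}\,\mathcal L+C_M.$$

The root $k_\infty$ is simple, so $k'(s_0)$ decays exponentially in $s_0$. For large $s_0$, and then large $b$, the right side is below $\delta\mathcal L/(2\pi)$.

The condition $2\pi\tilde K_n\le\bar k\mathcal L$ thus persists, and (S15) holds at every step. Since $G(z)\le g_{j-4}$ for $|z|\ge2^j$, and $\delta$ is arbitrary, part (c) follows. $\square$

## References

[1] H. Kunz and C.-E. Pfister, Commun. Math. Phys. **46**, 245 (1976).

[2] J. Fröhlich, R. Israel, E. H. Lieb, and B. Simon, Commun. Math. Phys. **62**, 1 (1978).

[3] C.-E. Pfister, Commun. Math. Phys. **79**, 181 (1981); P. Bruno, Phys. Rev. Lett. **87**, 137203 (2001).

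[4] M. Gagnebin and Y. Velenik, Commun. Math. Phys. **332**, 1235 (2014), and references therein.

[5] J. Sak, Phys. Rev. B **8**, 281 (1973).

[6] T. Xiao, D. Yao, C. Zhang, Z. Fan, and Y. Deng, arXiv:2404.08498 (2024).

[7] X. Pan, Z. Fan, and Y. Deng, arXiv:2609.39267 (2026).

[8] G. Giachetti, N. Defenu, S. Ruffo, and A. Trombettoni, Phys. Rev. Lett. **127**, 156801 (2021), arXiv:2104.13217.

[9] G. Giachetti, arXiv:2610.10171 (2026).

[10] G. Giachetti, N. Defenu, S. Ruffo, and A. Trombettoni, EPL **133**, 57004 (2021).

[11] J. Ginibre, Commun. Math. Phys. **16**, 310 (1970).

[12] J. Fröhlich and T. Spencer, Commun. Math. Phys. **81**, 527 (1981).

[13] A. Messager, S. Miracle-Solé, and C.-E. Pfister, Commun. Math. Phys. **58**, 19 (1978); C.-E. Pfister, Commun. Math. Phys. **86**, 375 (1982).

[14] A. Messager and S. Miracle-Solé, J. Stat. Phys. **17**, 245 (1977).

[15] J. Bricmont, J. Stat. Phys. **17**, 289 (1977).

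[16] N. D. Mermin, J. Math. Phys. **8**, 1061 (1967).
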